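\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[OT2,OT1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
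\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}

\title{A positive proportion of intersections of two quadrics in $\PP^5$\\ are rational over every completion of $\Q$ but not over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We show here that a threefold cut out by two randomly chosen quadratic forms over $\Q$ has a positive probability of being rational over $\R$ and over every $\Q_p$ while being irrational over $\Q$. We also show that, in every odd dimension, a positive proportion of intersections of two quadrics fail the Hasse principle for their maximal linear subspaces.

Let $g\geq1$ and $n=2g+2$. A pair $(A,B)$ of symmetric $n\times n$ integer matrices defines a variety
\[
Y(A,B):\quad u^tAu=u^tBu=0
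\]
in $\PP^{2g+1}$. It is smooth of dimension $2g-1$ exactly when the \emph{invariant form} $(-1)^{g+1}\det(Ax-By)$ has nonzero discriminant. We order pairs $(A,B)$ by the largest absolute value of their entries, and binary forms $f$ by the largest absolute value $H(f)$ of their coefficients. A \emph{positive proportion} always means a set of positive lower density.

A variety is \emph{rational} over a field $K$ if it is birational over $K$ to a projective space. Our first result is the following.

\begin{theorem}\label{thm:rat}
For a positive proportion of pairs $(A,B)$ of symmetric $6\times6$ integer matrices, the threefold $Y(A,B)$ is smooth, is rational over $\R$ and over $\Q_p$ for every prime $p$, and is not rational over $\Q$.
\end{theorem}

By work of Hassett--Tschinkel \cite{HT} and Benoist--Wittenberg \cite[Theorem A]{BW}, a smooth intersection of two quadrics in $\PP^5_K$ is rational over $K$ if and only if it contains a line defined over $K$. For general $g$, let $F(A,B)$ be the Fano variety of $(g-1)$-planes on $Y(A,B)$. These are the linear subspaces of largest dimension on $Y(A,B)$. Call a variety over $\Q$ \emph{locally soluble} if it has points over all completions of $\Q$. Theorem~\ref{thm:rat} then follows from the case $g=2$ of:

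\begin{theorem}\label{thm:lin}
Let $g\geq1$. For a positive proportion of pairs $(A,B)$ of symmetric integer matrices of size $2g+2$, the variety $Y(A,B)$ is smooth, and $F(A,B)$ is locally soluble but has a Brauer--Manin obstruction to the existence of a rational point.
\end{theorem}

The variety $F(A,B)$ is a torsor under the Jacobian $J$ of the hyperelliptic curve $z^2=f(x,y)$, where $f$ is the invariant form. Thus Theorem~\ref{thm:lin} asks for nonzero elements in the Tate--Shafarevich groups $\Sha(J)$. Our argument produces as many as we wish.

\begin{theorem}\label{thm:sha}
Let $g\geq1$ and $r\geq1$. For a positive proportion of integral binary forms $f$ of degree $2g+2$, the curve $z^2=f(x,y)$ is locally soluble and its Jacobian $J$ satisfies $\dim_{\F_2}\Sha(J)[2]\geq r$.
\end{theorem}

The proportions that the proofs give are very small, and we do not compute them.

The main difficulty is that an average over Selmer groups does not distinguish elements of $\Sha(J)$ from rational points. We must show that the Cassels--Tate pairing on $\Sel_2(J)$ is often nonzero, and we have no way to average this pairing. Instead, we prove that it cannot vanish on all members of a certain finite set of quadratic twists. This takes two steps.

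The first step is algebraic. Given a graph, we attach a prime to each vertex so that adjacency is recorded by quadratic residue symbols in the field $\Q[x]/(f(x,1))$. Sets of vertices then give both twists and Selmer classes. We show that the pairing of two such classes is half the number of edges between them, plus an unknown trilinear function (Proposition~\ref{prop:ct}). For a graph built from the Fano plane, there is a sum of these pairings in which every trilinear function cancels and the edge counts contribute $1$.

The second step makes the set of twists independent of $f$, which is needed to keep a positive density. The Chebotarev theorem supplies suitable primes for each $f$, but gives no bound uniform in $f$. We show by the geometry of numbers that, for most $f$, they can be found in a fixed finite set (Theorem~\ref{thm:cheb}).

The case $g=1$ of Theorem~\ref{thm:lin} concerns quartic curves in $\PP^3$, and Bhargava \cite{B2} proved that a positive proportion of these fail the Hasse principle. For $g=2$, Frei and Ji \cite{FJ} constructed an explicit threefold as in Theorem~\ref{thm:rat}. Kunyavskii \cite{Ku} gave tori and surfaces with the same property. We know of no earlier density result for $g\geq2$. For comparison, lines on smooth intersections of two quadrics in at least $11$ variables satisfy the Hasse principle \cite{BCR}. The cases $r\leq2$ of Theorem~\ref{thm:sha} follow from the work of Bhargava, Gross and Wang \cite{BGW}, together with \cite{PS}. The curves found in \cite{BGW} admit no locally soluble pencil of quadrics, so they do not contribute to Theorem~\ref{thm:lin}. Arbitrarily large Tate--Shafarevich groups in higher dimension were known in special families and among the twists of a fixed variety; see \cite{Fl,FS,Gr}.

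Several ideas in the proof come from earlier work. The use of a bounded set of twists over which an invariant has odd sum appears, for Selmer parity, in the appendix to \cite{BGW} by T.~and V.~Dokchitser. Adjusting Selmer groups one prime at a time is the method of Mazur and Rubin \cite{MR}. The behavior of the Cassels--Tate pairing under twisting was studied by Smith \cite{Sm}, Harpaz \cite{Ha} and Morgan \cite{Mo}, and summing it over several twists is an idea of Smith. The lattices of Section~\ref{sec:count} are a version of Swaminathan's parametrization \cite{Sw} of square roots of the inverse different, which was summed over leading coefficients for quartic forms in \cite{BSS}. The identity of Section~\ref{sec:ct} is modelled on the fact that the Fano matroid is not regular \cite{Tu}.

Section~\ref{sec:pencils} introduces our family of binary forms and the associated pencils of quadrics, and Section~\ref{sec:local} treats these over local fields. Section~\ref{sec:count} contains the counting argument and the Chebotarev theorem with bounded primes. In Section~\ref{sec:graph} we construct the twists attached to a graph, and in Section~\ref{sec:ct} we study their Cassels--Tate pairings. Theorems~\ref{thm:rat}--\ref{thm:sha} are deduced in Section~\ref{sec:proofs}.

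\section{Binary forms, trace forms, and pencils of quadrics}\label{sec:pencils}

Throughout, $n=2g+2\geq4$ and $h=n/2$. For a binary $n$-ic form $f$ with leading coefficient $f_0$, we write $f(x)=f(x,1)$. If $f$ is integral, we say that a prime $\ell\nmid f_0$ has \emph{type I} (resp.\ \emph{type II}) if $f(x)$ modulo $\ell$ is a product of distinct irreducible factors of degrees $1,n-1$ (resp.\ $1,1,n-2$).

Fix a compact box $\mathcal B\subset\R^{n+1}$ with nonempty interior, consisting of forms with $f_0>0$ and with $n$ distinct negative real roots. Let $\FF(X)$ be the set of irreducible integral forms $f\in X\mathcal B$ whose discriminant $\Delta(f)$ is squarefree and for which every prime $\ell\leq4n^2$ has type I. Such forms are primitive.

\begin{lemma}\label{lem:family}
For large $X$ we have $\#\FF(X)\gg X^{n+1}$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{BSW}, the forms with squarefree discriminant have positive density, equal to the product of the local densities. So they differ from the forms with $\ell^2\nmid\Delta(f)$ for all $\ell\leq y$ by a set whose density tends to $0$ as $y\to\infty$. We may therefore impose the box and the congruence conditions, which make $\Delta(f)$ prime to every $\ell\leq4n^2$. Reducible forms have density $0$.
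\end{proof}

Let $f\in\FF(X)$, let $L=\Q(\theta)$ with $f(\theta)=0$, and let $\OO$ and $\fd$ be the ring of integers and the different of $L$. Put $\fn=\{u\in\OO:u\theta\in\OO\}$. The order attached to $f$ has discriminant $\Delta(f)$, so it equals $\OO$. The standard description of this order and its dual (see \cite[\S2]{BGW}) gives
\begin{equation}\label{eq:diff}
\OO/\fn\cong\Z/f_0\Z,\qquad \fd=f'(\theta)\,\fn^{n-2}.
\end{equation}
If $q$ has type II, we denote the primes above it by $\fa_q,\fb_q,\fc_q$, where $\fc_q$ has degree $n-2$. The \emph{marked prime} $\fp_q$ is $\fc_q$ if $q$ has type II, and is the prime of degree $1$ above $q$ if $q$ has type I.

Let $K$ be a field containing $\Q$, and put $L_K=L\otimes K$. For $\alpha\in L_K^\times$, define
\[
G_\alpha(u,w)=\Tr\bigl(\alpha uw/f'(\theta)\bigr)\qquad(u,w\in L_K).
\]
By Euler's lemma, $\Tr(\beta\theta^i/f'(\theta))=0$ for all $0\leq i\leq n-2$ if and only if $\beta\in K$. In particular $G_1$ is hyperbolic. Also $\det G_\alpha=N(\alpha)\det G_1$. Put $F_\alpha=F(G_\alpha,G_{\alpha\theta})$; this variety depends only on $\alpha$ modulo $K^\times L_K^{\times2}$.

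For $d\in\Q^\times$, let $C_d$ be the curve $z^2=df(x,y)$ and let $J_d$ be its Jacobian. We say that $\alpha$ \emph{belongs to $d$} if $N(\alpha)\in df_0K^{\times2}$. In that case $(G_\alpha,G_{\alpha\theta})$ has invariant form $df$ in a suitable basis.

All the $J_d$ have the same $2$-torsion module $M=(\Res_{L/\Q}\mu_2)_{N=1}/\mu_2$. Let
\[
j_d:H^1(K,M)\to H^1(K,J_d)
\]
be the natural map. An element $z\in L_K^\times$, together with a square root of $N(z)$ in $K$, defines a class $[z]\in H^1(K,M)$, additively in these data. If $f$ has a root in $K$, then $[z]$ does not depend on the square root, and
\begin{equation}\label{eq:zero}
[z]=0\iff z\in K^\times L_K^{\times2}.
\end{equation}

\begin{proposition}\label{prop:pencil}
Let $d\in\Q^\times$.
\begin{enumerate}
\item[\rm(a)] If $\alpha$ belongs to $d$, then $F_\alpha$ is a torsor under $J_d$. If moreover $z$ has square norm, then $[F_{\alpha z}]=\pm[F_\alpha]+j_d[z]$ in $H^1(K,J_d)$.
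\item[\rm(b)] If $x_0\in K$ and $df(x_0)\in K^{\times2}$, then $x_0-\theta$ belongs to $d$ and $F_{x_0-\theta}(K)\neq\varnothing$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is from \cite{W} and \cite[Theorem 23 and \S\S6, 8]{BGW}. For (b), we have $N(x_0-\theta)=f(x_0)/f_0$, and the span of $1,\theta,\ldots,\theta^{g-1}$ is isotropic for both forms by Euler's lemma.
\end{proof}

\section{Local fields}\label{sec:local}

In this section $f\in\FF(X)$, and $d\equiv1\pmod8$ is a positive squarefree integer whose prime factors all have type I or II. Write $L_v=L\otimes\Q_v$. Let $\KK_v(d)\subset H^1(\Q_v,M)$ be the kernel of $j_d$, which is the image of $J_d(\Q_v)/2J_d(\Q_v)$. If $z$ has even valuation at an odd prime $\fp$, we put $(z/\fp)=1$ or $-1$ according as $z$ is or is not a square in $L_\fp$.

\begin{lemma}\label{lem:local}
For every place $v$ there is an $x_v\in\Q_v$ with $df(x_v)\in\Q_v^{\times2}$. In particular, $C_d$ is locally soluble. Now let $\ell$ be an odd prime, let $z\in L_\ell^\times$ have square norm and even valuations, and let $\alpha\in L_\ell^\times$ belong to $d$.
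\begin{enumerate}
\item[\rm(a)] If $\ell$ has type I, then $H^1(\Q_\ell,M)=0$ and $F_\alpha(\Q_\ell)\neq\varnothing$.
\item[\rm(b)] The class $[z]$ is unramified. If $\ell\nmid d$, then $\KK_\ell(d)$ is the group of unramified classes, and $F_\alpha(\Q_\ell)\neq\varnothing$ provided that $\alpha\fn$ has even valuations above $\ell$.
\item[\rm(c)] Suppose that $\ell$ has type II. Then the group of unramified classes has order $2$ and is its own annihilator under the local Tate pairing, and $[z]=0$ if and only if $(z/\fc_\ell)=1$.
\item[\rm(d)] Suppose that $\ell\mid d$ has type II, and let $a\in\Z_\ell$ be the root of $f$ corresponding to $\fa_\ell$. If $\alpha$ has odd valuation at $\fa_\ell$ only, and $(\alpha/\fc_\ell)=((a-\theta)/\fc_\ell)$, then $F_\alpha(\Q_\ell)\neq\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f$ has a root in $\Q_v$, we can choose $x_v$ close to it. This covers $v=\infty$, the primes up to $4n^2$, and the primes dividing $d$. Modulo any odd prime $\ell$, the form $f$ has at least $n-2$ simple roots, as $\ell^2\nmid\Delta(f)$. So for $\ell>4n^2$ with $\ell\nmid d$, the Weil bound gives an $x_\ell\in\Z_\ell$ with $df(x_\ell)\in\Z_\ell^{\times2}$.

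(a) When $f$ has a rational root, $M$ is the module of even subsets of the other $n-1$ roots. Thus $M(\Q_\ell)$ has order $1$ in type I and order $2$ in type II. Since $M$ is self-dual, $\#H^1(\Q_\ell,M)=\#M(\Q_\ell)^2$. Proposition~\ref{prop:pencil} now gives $[F_\alpha]=\pm[F_{x_\ell-\theta}]=0$.

(b) Over the maximal unramified extension $\Q_\ell^{\rm ur}$, the element $z$ is a square and $f$ has a root. So $[z]$ is unramified by \eqref{eq:zero}. Let $\ell\nmid d$. The model $z^2=df(x,y)$ over $\Z_\ell$ is regular with geometrically integral special fiber. Hence the N\'eron model of $J_d$ has connected special fiber \cite[\S9.5]{BLR}, and $J_d(\Q_\ell^{\rm ur})$ is $2$-divisible. So $\KK_\ell(d)$ lies in the group of unramified classes, and both groups have order $\#M(\Q_\ell)$.

For the last assertion we may assume $\ell>4n^2$, by (a). The ideal $(x_\ell-\theta)\fn$ is integral at $\ell$, and its norm $f(x_\ell)$ is a unit. Thus $\alpha/(x_\ell-\theta)$ has even valuations, its class lies in $\KK_\ell(d)$, and Proposition~\ref{prop:pencil} applies.

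(c) The first assertion is local duality for an unramified module. For the second, we may assume that $z$ is a unit. Units of $\Q_\ell$ are squares in $L_{\fc_\ell}$, and a unit of $L_{\fc_\ell}$ is a square if and only if its norm is a square. If $(z/\fc_\ell)=1$, the other two components of $z$ therefore agree modulo squares, and $z\in\Q_\ell^\times L_\ell^{\times2}$. If $(z/\fc_\ell)=-1$, then $z\notin\Q_\ell^\times L_\ell^{\times2}$. Now use \eqref{eq:zero}.

(d) Take $x_\ell\equiv a\pmod\ell$. Then $x_\ell-\theta$ has odd valuation at $\fa_\ell$ only. So $[\alpha/(x_\ell-\theta)]=0$ by (c), and Proposition~\ref{prop:pencil} applies.
\end{proof}

A global class ramified at a single prime of type II satisfies the twisted local condition there automatically.

\begin{lemma}\label{lem:auto}
Let $q\mid d$ have type II. Suppose that $z\in L^\times$ is a square in $L_2$ and in $L_\infty$, and has odd valuation exactly at $\fc_q$. Then $N(z)$ is a square, and the restriction of $[z]$ to $\Q_q$ is ramified and lies in $\KK_q(d)$.
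\end{lemma}

\begin{proof}
The norm is positive with even valuations, so it is a square. The class is ramified at $q$ by \eqref{eq:zero} for $K=\Q_q^{\rm ur}$.

The form $G_z$ has the same determinant as $G_1$, and it is hyperbolic over $\R$ and $\Q_2$. Write $(z)=\fc_q\fs^2\fn^{2-n}$. By \eqref{eq:diff}, the lattice $\fs^{-1}$ is unimodular for $G_z$ away from $q$. So $G_z$ is hyperbolic at all odd $\ell\neq q$, and hence also at $q$, by Hilbert reciprocity.

Write $f(x)=(x-a)(x-b)\varphi(x)$ over $\Z_q$, and let $z_a,z_b$ be the components of $z$ at $\fa_q,\fb_q$. Let $\equiv$ denote equality modulo squares. Over $\Q_q$, the form $G_z$ is the sum of $\langle z_a/f'(a),z_b/f'(b)\rangle$ and $q$ times a unimodular form. By Springer's theorem the binary summand is hyperbolic. Since $f'(a)f'(b)=-(a-b)^2\varphi(a)\varphi(b)$, we get
\begin{equation}\label{eq:spin}
z_az_b\equiv\varphi(a)\varphi(b).
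\end{equation}
Choose $a',b'\in\Z_q$ congruent to $a,b$ modulo $q$ such that $df(a')$ and $df(b')$ are nonzero squares. Put $w=(a'-\theta)(b'-\theta)$. Then $[w]\in\KK_q(d)$ by Proposition~\ref{prop:pencil}. We have $w_a\equiv-d\varphi(a)$ and $w_b\equiv-d\varphi(b)$, and $w$ is a unit at $\fc_q$. Thus $-dwz$ has square norm and even valuations. By \eqref{eq:spin}, the product of its first two components is a square, so it is a square at $\fc_q$. Lemma~\ref{lem:local}(c) gives $[z]=[w]$.
\end{proof}

\section{Counting square classes, and a Chebotarev theorem with bounded primes}\label{sec:count}

Fix an even squarefree integer $Q>0$. For $f\in\FF(X)$, let $H_Q(f)\subset L^\times/L^{\times2}$ be the finite group of classes with even valuation at every prime not dividing $Q$. Let $H_Q^0(f)$ be the subgroup of classes represented by rational numbers. Every rational prime has an unramified prime of $L$ above it, so $H_Q^0(f)$ is generated by $-1$ and the prime factors of $Q$. The goal of this section is the following.

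\begin{theorem}\label{thm:cheb}
Fix $Q$, a type $\tau\in\{{\rm I},{\rm II}\}$, and $\epsilon>0$. Let $T$ be a finite set of primes not dividing $Q$, modulo each of which $-1$ and all prime factors of $Q$ are squares. Suppose that $\#T$ is sufficiently large in terms of $n$, $\mathcal B$, $Q$ and $\epsilon$. Then for large $X$, all but at most $\epsilon X^{n+1}$ forms $f\in\FF(X)$ have the following property: every character of $H_Q(f)/H^0_Q(f)$ equals $(\,\cdot\,/\fp_q)$ for some $q\in T$ of type $\tau$.
\end{theorem}

Implied constants in this section may depend on $n$, $\mathcal B$ and $Q$, but not on $T$. We write $\mathcal Z(X)$ for the set of pairs $(f,z)$ with $f\in\FF(X)$ and $z\in H_Q(f)\setminus H^0_Q(f)$.

\subsection{The lattice of a square class}

Let $(f,z)\in\mathcal Z(X)$, and choose a representative $z\in L^\times$. Write $(z)=\fe\fs^2\fn^{2-n}$, where $\fe$ is a squarefree ideal dividing $Q$, and put $\Lambda=\fs^{-1}$. By \eqref{eq:diff}, the form $G=G_z$ is integral on $\Lambda$, with dual lattice $\fe^{-1}\Lambda$. Give $\Lambda$ the Euclidean norm
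\[
|u|^2=\sum_{\sigma:L\to\R}\bigl|\sigma(z/f'(\theta))\bigr|\,\sigma(u)^2,
\]
and let $\lambda_1\leq\cdots\leq\lambda_n$ be its successive minima. A change of representative gives isomorphic data. In a suitable orthonormal basis, $G$ is diagonal with entries $\pm1$. So the Euclidean dual of $\Lambda$ is isometric to $\fe^{-1}\Lambda$, which lies between $\Lambda$ and $Q^{-1}\Lambda$. The transference theorem gives
\begin{equation}\label{eq:transfer}
\lambda_i\lambda_{n+1-i}\asymp1.
\end{equation}

Put $\theta_0=\theta$ and $m_0=f_0$. For $1\leq k\leq n$, put $\theta_k=1/(\theta-k)$ and $m_k=f(k)$. Then $\theta_k$ is a root of the form $f(kx+y,x)$, whose leading coefficient is $m_k$. Our choice of $\mathcal B$ ensures that $m_k\asymp X$ and that the conjugates of $\theta_k$ are bounded. Fix $0\leq k\leq n$, and put $m=m_k$ and $C(u,w)=G(u,\theta_kw)$. Then
\begin{equation}\label{eq:size}
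|G(u,w)|,\ |C(u,w)|\ll|u|\,|w|.
\end{equation}
Once a basis of $\Lambda$ is chosen, we regard $G$ and $C$ as matrices.

\begin{lemma}\label{lem:rankone}
There are $c\in\Z/m\Z$ with $\gcd(c,m)\mid Q$, and a primitive vector $l\in(\Z/m\Z)^n$, such that
\begin{equation}\label{eq:rankone}
C_{ij}\equiv c\,l_il_j/m\pmod\Z\qquad\text{for all }i,j.
\end{equation}
The tuple $(k,m,G,C)$ determines $(f,z)$, and it determines the basis up to sign.
\end{lemma}

\begin{proof}
Let $\fn_k=\OO\cap\theta_k^{-1}\OO$. By \eqref{eq:diff} applied to $\theta_k$, the group $\Lambda/\fn_k\Lambda$ is cyclic of order $m$. Modulo $\Z$, the form $C$ factors through this group, which gives \eqref{eq:rankone}. If $C(\Lambda,w)\subset\Z$ with $w\in\Lambda$, then $Q\theta_kw\in\Lambda$, so $Qw\in\fn_k\Lambda$. Hence $\gcd(c,m)\mid Q$.

Multiplication by $\theta_k$ has matrix $G^{-1}C$. Its characteristic polynomial and $m$ determine $f$. The $L$-module structure and $G$ then determine $z$ modulo squares. An $L$-linear isometry of $G$ is $\pm1$.
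\end{proof}

Replacing $(c,l)$ by $(ca^{-2},al)$ with $a\in(\Z/m\Z)^\times$ gives $\phi(m)$ distinct representations \eqref{eq:rankone} of the same $C$, where $\phi$ is Euler's function.

The next lemma corresponds to the description of the distinguished orbits in \cite{SW}.

\begin{lemma}\label{lem:ranktwo}
If $E\subset L$ is an isotropic subspace for $G$ of dimension $h$, then $C|_E$ has rank at least $2$.
\end{lemma}

\begin{proof}
Otherwise the map $E\to L/E$, $u\mapsto\theta_ku$, has rank at most $1$. The successive conditions $\theta_ku\in E,\ldots,\theta_k^{h-1}u\in E$ then each have codimension at most $1$, so some nonzero $u\in E$ satisfies them all. Put $w=\theta_k^{h-1}u$ if $k\geq1$, and $w=u$ if $k=0$. Then $E$ is spanned by $w,\theta w,\ldots,\theta^{h-1}w$. By Euler's lemma $zw^2\in\Q$, contrary to $z\notin H^0_Q(f)$.
\end{proof}

\subsection{The cusp}

\begin{proposition}\label{prop:cusp}
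There is a $\delta>0$ such that, for small $\eta>0$, the number of $(f,z)\in\mathcal Z(X)$ with $\lambda_1<\eta$ is $O(\eta^\delta X^{n+1})$.
\end{proposition}

\begin{proof}
Put $\kappa=1/(2n^2+6)$. Fix powers of two $t=t_1\leq\cdots\leq t_h\ll1$ with $t$ small, and put $t_{n+1-i}=1/t_i$ for $i\leq h$. We show that $O(t^\kappa X^{n+1})$ pairs satisfy $t_i\leq\lambda_i<2t_i$ for all $i\leq h$. This suffices, since each $t$ occurs in $O(|\log t|^{h-1})$ such tuples. By \eqref{eq:transfer}, we have $\lambda_i\asymp t_i$ for all $i$.

\smallskip\noindent\emph{Reduction to classes modulo $\Z$.}
Take a basis $e_1,\ldots,e_n$ of $\Lambda$ with $|e_i|\ll t_i$. Adding to each $e_j$ multiples $a_{ij}e_i$, where $i<j$ and $0\leq a_{ij}\leq\lambda_j/\lambda_i$, we obtain
\[
\gg U:=\prod_{i<j}t_j/t_i
\]
bases with $|e_i|\ll t_i$ and with the same first vector. The elements $\theta_1,\ldots,\theta_n$ form a $\Q$-basis of $L$, so we can choose $k\geq1$ with $C_{11}\neq0$. We fix $k$.

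By \eqref{eq:size}, the number of possible $G$ is $O(P)$, where $P=\prod_{i\leq j}\max(1,t_it_j)$. The number of possible $C$ in a given class modulo $\Z$ is also $O(P)$. We have
\[
P\asymp\prod_{i\leq j,\ i+j\leq n}(t_it_j)^{-1},\qquad U=\prod_{i+j\leq n}(t_it_j)^{-1},
\]
where the second product is over ordered pairs. Thus $P^2/U\asymp(t_1\cdots t_h)^{-2}$. Let $\mathcal N$ be the number of pairs $(m,C\bmod\Z)$ that occur. By Lemma~\ref{lem:rankone}, it is enough to prove that
\begin{equation}\label{eq:goal}
\mathcal N\ll t^\kappa(t_1\cdots t_h)^2X^{n+1}.
\end{equation}
Note that $(t_1\cdots t_h)^2\geq t^n$.

\smallskip\noindent\emph{A bound from the first row.}
The integers $b_{ij}=mC_{ij}$ satisfy $b_{ij}\equiv cl_il_j\pmod m$ and $b_{ij}\ll Xt_it_j$. As $b_{11}\neq0$, we may assume $Xt^2\gg1$. Fix $m$ and $s=\gcd(l_1,m)$. There are at most $m/s$ choices of $l_1$.

Given $l_1$, the integer $b_{11}$ is a nonzero multiple of $\gcd(l_1^2,m)$ of size $O(Xt^2)$, and each value allows $\gcd(l_1^2,m)$ values of $c$. So there are $O(Xt^2)$ choices of $c$. Next, $\gcd(cl_1,m)$ divides $b_{11}$, so it is $O(Xt^2)$. The same reasoning then gives $O(Xtt_j)$ choices of $l_j$ for each $j\geq2$.

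Since $\prod_jt_j=1$, we obtain $O(mX^nt^n/(s\phi(m)))$ classes for the given $m$ and $s$. The sum of $m/\phi(m)$ over the multiples $m\ll X$ of $s$ is $O(X/\phi(s))$. Hence, for any $s_0\geq1$, the contribution to $\mathcal N$ from $s\geq s_0$ is
\begin{equation}\label{eq:first}
\ll X^{n+1}t^n\sum_{s\geq s_0}\frac1{s\phi(s)}\ll\frac{X^{n+1}t^n}{s_0}.
\end{equation}
If $t_h\geq t^{1-\kappa}$, then \eqref{eq:goal} follows on taking $s_0=1$. Otherwise we take $s_0=t^{-\kappa}$, and are left with the case
\[
t_h<t^{1-\kappa},\qquad \gcd(b_{11},m)\leq Qs^2\leq Qt^{-2\kappa}.
\]

\smallskip\noindent\emph{The remaining case.}
As $t$ is small, \eqref{eq:size} shows that the integral form $G$ vanishes on the span of $e_1,\ldots,e_h$. By Lemma~\ref{lem:ranktwo}, the quadratic form $C_{11}C(u,u)-C(e_1,u)^2$ is nonzero on this span. It is therefore nonzero at some $u=e_i+e_j$ with $2\leq i\leq j\leq h$. Fix $i$ and $j$, and put $b=b_{11}$, $w=mC(u,u)$ and $y=b_{1i}+b_{1j}$. By \eqref{eq:rankone},
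\begin{equation}\label{eq:minor}
bw-mm'=y^2
\end{equation}
for an integer $m'\neq0$. Here $|b|,|w|,|y|\leq R$ with $R\asymp Xt^{2-2\kappa}$ and $1\leq R\leq X$, and $m'\ll R^2/X$.

We claim that \eqref{eq:minor} has $O(R^3)$ such solutions. Fix $y,b,m'$, and put $e=\gcd(b,m')$, which must divide $y^2$. The number of pairs $(w,m)$ is
\[
\ll1+e\min\bigl(R/|m'|,\,X/|b|\bigr)\leq1+e\bigl(XR/|bm'|\bigr)^{1/2}.
\]
The first term contributes $O(R^4/X)=O(R^3)$ in total. For fixed $y$ and $e$, the second term sums to $O(R^2/e)$. For each $e\leq R$ there are $O(R/\sqrt e)$ values of $y$ with $e\mid y^2$. Summing over $e$ proves the claim.

The entry $b_{1j}$ is determined by $y$ and the other entries of the first row. So the number of choices for $m$ and the whole first row is
\[
\ll R^3\prod_{j'\neq1,j}Xtt_{j'}\ll X^{n+1}t^{n+2-6\kappa}.
\]
Finally, the congruences $b_{11}b_{i'j'}\equiv b_{1i'}b_{1j'}\pmod m$ leave at most $\gcd(b_{11},m)$ choices for each other entry modulo $m$. This case therefore contributes $O(X^{n+1}t^{n+2-6\kappa-2n^2\kappa})=O(X^{n+1}t^{n+1})$, which proves \eqref{eq:goal}.
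\end{proof}

\subsection{The main body}

For $q\in T$, put $s_q(f,z)=(z/\fp_q)$ if $q$ has type $\tau$, and $s_q(f,z)=0$ otherwise.

\begin{proposition}\label{prop:main}
Let $\mathcal Z_\eta(X)$ be the set of pairs in $\mathcal Z(X)$ with $\lambda_1\geq\eta$. If $X$ is large in terms of $\eta$ and $T$, then
\[
\#\mathcal Z_\eta(X)\ll_\eta X^{n+1},\qquad
\sum_{(f,z)\in\mathcal Z_\eta(X)}\Bigl(\sum_{q\in T}s_q(f,z)\Bigr)^2\ll_\eta\#T\cdot X^{n+1}.
\]
\end{proposition}

\begin{proof}
Take $k=0$. By \eqref{eq:transfer} and \eqref{eq:size}, there is a basis in which $G$ and $C$ lie in a box $\Omega$ that depends only on $\eta$. Fix $G$; it is invertible modulo every $q\in T$.

We first express $s_q$ in terms of $m$ and $C$. It vanishes if $q\mid m$. Otherwise, let $\Theta=G^{-1}C\bmod q$, with characteristic polynomial $\chi$. Then $s_q=0$ unless $\chi$ has the factorization prescribed by $\tau$. In that case $\F_q^n$ is a free module of rank one over $\F_q[\Theta]$, which is a product $\prod_{i=1}^ak_i$ of $a=2$ or $3$ fields. We can write $G(u,w)=\sum_i\Tr(\xi_iu_iw_i)$, where $\xi_i\in k_i^\times$ is well defined modulo squares. Choosing the representative $z$ prime to $q$, we see that $s_q$ is the quadratic character of $\xi_im\chi'(\Theta)$ in the marked factor $k_i$.

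This recipe defines $s_q$ for every symmetric matrix $C$ over $\F_q$, and its mean over all such $C$ is zero. Indeed, fix $\chi$. The $O(G)(\F_q)$-orbits of self-adjoint operators with characteristic polynomial $\chi$ correspond to the tuples of square classes $(\xi_i)$ that give the determinant of $G$. This condition prescribes only the product of the $a\geq2$ quadratic characters. All these orbits have stabilizer $\{\pm1\}^a$, so the two values of $s_q$ occur equally often. Hence $(\sum_qs_q)^2$ has mean at most $\#T$ over $C$ modulo $W$, where $W$ is the product of the primes in $T$ not dividing $m$.

Now let $(c,l)$ range over all of $(\Z/m\Z)^{n+1}$. The points $(cl_il_j/m)_{i\leq j}$ become equidistributed modulo $\Z$ as $m\to\infty$. To see this, note that the normalized Weyl sum attached to a nonzero integral quadratic form $\Psi$ is the proportion of $l$ with $\Psi(l)\equiv0\pmod m$. This proportion is multiplicative in $m$, is at most $1$, and tends to $0$ along prime powers. So it tends to $0$.

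Given an integral symmetric matrix $C_0$, the substitution $C=C_0+WC'$ turns \eqref{eq:rankone} into the same condition on $C'$, with $c$ replaced by $cW^{-1}$. Therefore the number of triples $(c,l,C)$ satisfying \eqref{eq:rankone}, with $C\in\Omega$ and $C\equiv C_0\pmod W$, is
\[
\bigl(\operatorname{Vol}(\Omega)\,W^{-n(n+1)/2}+o(1)\bigr)m^{n+1}.
\]
Each pair $(f,z)$ accounts for at least $\phi(m)$ triples, and all our summands are nonnegative. Both bounds now follow from $\sum_{m\asymp X}m^{n+1}/\phi(m)\ll X^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cheb}]
By Proposition~\ref{prop:cusp}, we can choose $\eta$ so that at most $\epsilon X^{n+1}/3$ forms have a class with $\lambda_1<\eta$. Proposition~\ref{prop:main} and the Cauchy--Schwarz and Markov inequalities then give a constant $K_0$, independent of $T$, such that
\[
\sum_{z\in H_Q(f)\setminus H^0_Q(f)}\Bigl|\sum_{q\in T}s_q(f,z)\Bigr|\leq K_0\sqrt{\#T}
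\]
outside a further $\epsilon X^{n+1}/3$ forms. Having type $\tau$ at $q$ is a congruence condition modulo $q$ whose density is at least some $c_n>0$. By Chebyshev's inequality, at least $c_n\#T/2$ primes of $T$ have type $\tau$, for all but $O(X^{n+1}/\#T)$ forms.

For the remaining $f$ and any character $\psi$ of $H_Q(f)/H^0_Q(f)$, we have
\[
\sum_{z\in H_Q(f)/H_Q^0(f)}\psi(z)\sum_{q\in T}s_q(f,z)\geq\tfrac12c_n\#T-K_0\sqrt{\#T}>0
\]
when $\#T$ is large. By orthogonality, $\psi=(\,\cdot\,/\fp_q)$ for some $q\in T$ of type $\tau$.
\end{proof}

\section{The twists attached to a graph}\label{sec:graph}

Let $\Gamma$ be a simple graph on $\{1,\ldots,\nu\}$, and write $i\sim j$ for adjacency. A \emph{realization} of $\Gamma$ for $f$ consists of the following data:
\begin{itemize}
\item distinct primes $p_0,\ldots,p_\nu$ of type I and $q_1,\ldots,q_\nu$ of type II, all congruent to $1$ modulo $8$, and each a quadratic residue modulo the others;
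\item elements $z_1,\ldots,z_\nu$ and $\pi_0,\ldots,\pi_\nu$ of $L^\times$.
\end{itemize}
For a set $D$ of vertices, put
\[
d_D=p_0\prod_{i\in D}p_iq_i,\qquad \alpha_D=\pi_0\prod_{i\in D}\pi_i.
\]
Write $\fa_i,\fb_i,\fc_i$ for the primes above $q_i$. We require:
\begin{enumerate}
\item[(R1)] $z_i$ is a square in $L_2$ and $L_\infty$, and has odd valuation exactly at $\fc_i$;
\item[(R2)] for $i\neq j$, we have $(z_i/\fc_j)=-1$ if and only if $i\sim j$;
\item[(R3)] for every $D$, the element $\alpha_D$ belongs to $d_D$, the ideal $\alpha_D\fn$ has even valuations away from $2d_D$, and $F_{\alpha_D}$ is locally soluble.
\end{enumerate}

\begin{proposition}\label{prop:graph}
Given $\Gamma$, there is a finite set $T$ of primes such that, for all large $X$, at least half of the forms in $\FF(X)$ admit a realization of $\Gamma$ with all its primes in $T$.
\end{proposition}

\begin{proof}
By Dirichlet's theorem and quadratic reciprocity, there is an infinite set of primes congruent to $1$ modulo $8$, each a quadratic residue modulo the others. We choose disjoint finite subsets $T_0,\ldots,T_{2\nu}$ of it in turn. Let $Q_e$ be twice the product of the primes in $T_0\cup\cdots\cup T_{e-1}$. Take $T_e$ large enough for Theorem~\ref{thm:cheb} with $Q=Q_e$, using type I for even $e$ and type II for odd $e$. If $\epsilon$ is small, then by Lemma~\ref{lem:family} at least half of the forms satisfy all $2\nu+1$ conclusions. Let $f$ be such a form, and let $T=\bigcup_eT_e$.

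At stage $e$, suppose that we are given $\xi_v\in L_v^\times$ for $v\mid Q_e\infty$, and an ideal $\fm$ prime to $Q_e$. Define a character of $H_{Q_e}(f)$ by
\[
\psi(z)=(z/\fm)\prod_{v\mid Q_e\infty}(z,\xi_v)_v,
\]
where $(\ ,\ )_v$ is the product of the Hilbert symbols at the places above $v$. Suppose that $\psi$ is trivial on $H^0_{Q_e}(f)$. Then $\psi=(\,\cdot\,/\fp_q)$ for some $q\in T_e$ of the chosen type. By class field theory, $H_{Q_e}(f)$ is dual to the quotient of the id\`ele class group of $L$ by the squares and the local units away from $Q_e\infty$. So there is a $\beta\in L^\times$ such that
\begin{itemize}
\item $\beta/\xi_v$ is a square for every $v\mid Q_e\infty$;
\item $\beta\fm\fp_q$ has even valuations away from $Q_e$.
\end{itemize}
We call $(q,\beta)$ the output of the stage. To check triviality on $H^0_{Q_e}(f)$, we use that $(a,\xi_v)_v$ is the Hilbert symbol of $a$ and $N\xi_v$ over $\Q_v$ when $a$ is rational. Below, $\xi_v=1$ and $\fm=\OO$ unless we say otherwise.

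\smallskip\noindent\emph{Stage $0$.}
For $v=2,\infty$, choose $x_v$ with $f(x_v)\in\Q_v^{\times2}$, and put $\xi_v=x_v-\theta$. Let $\fm$ be the odd part of $\fn$. For $a=-1,2$, the value $\psi(a)$ is the product of the Hilbert symbols of $a$ and $f_0$ over all places of $\Q$, which is $1$. Call the output $(p_0,\pi_0)$.

\smallskip\noindent\emph{Stage $2i-1$.}
For each $j<i$ with $j\sim i$, let $\xi_{q_j}$ be $1$ at $\fa_j$ and a nonsquare unit at both $\fb_j$ and $\fc_j$. Its norm is a square, so $\psi$ is trivial on rational classes. Call the output $(q_i,z_i)$. For $z\in H_{Q_{2i-1}}(f)$ we have
\begin{equation}\label{eq:recip}
(z/\fc_i)=\psi(z)=\prod_{j<i,\ j\sim i}(-1)^{\ord_{\fb_j}z+\ord_{\fc_j}z}.
\end{equation}

\smallskip\noindent\emph{Stage $2i$.}
Let $a_i\in\Z_{q_i}$ be the root corresponding to $\fa_i$. Choose a unit $w$ of $L_{\fc_i}$ with $(\pi_0w/\fc_i)=((a_i-\theta)/\fc_i)$. Let $\xi_{q_i}$ have components $q_i,N(w),w$ at $\fa_i,\fb_i,\fc_i$. Its norm is $q_i$ times a square. The Hilbert symbol of $a$ and $q_i$ over $\Q_{q_i}$ is $1$ for $a=-1$ and for every prime $a\mid Q_{2i}$, so $\psi$ is trivial on rational classes. Call the output $(p_i,\pi_i)$.

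\smallskip
Condition (R1) holds by construction. Condition (R2) holds by construction for $j<i$, and by \eqref{eq:recip} for $j>i$.

For $i\geq1$, the element $\pi_i$ is a square at $2$ and $\infty$, and has odd valuation exactly at $\fa_i$ and $\fp_{p_i}$. Comparing signs and valuations, we find that $N\pi_0\in f_0p_0\Q^{\times2}$ and $N\pi_i\in p_iq_i\Q^{\times2}$. This gives the first two parts of (R3). We also have $(\pi_i/\fc_j)=1$ for distinct $i,j\geq1$, by construction if $j<i$ and by \eqref{eq:recip} if $j>i$.

Finally, $F_{\alpha_D}$ has points at $2$ and $\infty$ by Proposition~\ref{prop:pencil}(b). It has points at the primes $p_i$ by Lemma~\ref{lem:local}(a), at the odd primes not dividing $d_D$ by Lemma~\ref{lem:local}(b), and at $q_i$ for $i\in D$ by Lemma~\ref{lem:local}(d).
\end{proof}

\section{The Cassels--Tate pairing and the Fano plane}\label{sec:ct}

\subsection{A formula for the pairing}

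Fix a realization of $\Gamma$ for $f$, and write $J_D=J_{d_D}$. Choose square roots of the $N(z_i)$ and cocycles $c_i$ representing the classes $[z_i]\in H^1(\Q,M)$. For a set $S$ of vertices, put $c_S=\sum_{i\in S}c_i$. By Lemmas~\ref{lem:local} and~\ref{lem:auto}, these classes have the following local behavior.
\begin{itemize}
\item If $v\neq q_1,\ldots,q_\nu$, then every $c_i$ lies in $\KK_v(d_D)$ for every $D$.
\item If $i\neq j$, then $c_i$ is unramified at $q_j$, and is nonzero there exactly when $i\sim j$. It lies in $\KK_{q_j}(d_D)$ if $j\notin D$.
\item The class $c_j$ is ramified at $q_j$, and lies in $\KK_{q_j}(d_D)$ if $j\in D$.
\end{itemize}
Call $S$ \emph{even in $D$} if $S\subset D$ and every vertex of $D$ has an even number of neighbors in $S$. In that case $c_S\in\Sel_2(J_D)$.

Let $\langle\ ,\ \rangle_D$ be the Cassels--Tate pairing pulled back to $\Sel_2(J_D)$, with values in $\frac12\Z/\Z=\F_2$. Let $e(S,S')$ be the number of pairs $(i,j)\in S\times S'$ with $i\sim j$. A function of three sets of vertices, with values in an $\F_2$-vector space, will be called \emph{trilinear} if it has the form
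\[
(S,S',D)\longmapsto\sum_{i\in S}\sum_{j\in S'}\Bigl(\beta_{ij}+\sum_{k\in D}\beta_{ijk}\Bigr).
\]

\begin{proposition}\label{prop:ct}
There is a trilinear function $\Phi$ with values in $\F_2$ such that
\[
\langle c_S,c_{S'}\rangle_D=\tfrac12e(S,S')+\Phi(S,S',D)
\]
whenever $S$ and $S'$ are even in $D$.
\end{proposition}

\begin{proof}
We recall the Weil pairing definition of the Cassels--Tate pairing (\cite[\S12.2]{PS}, \cite[\S5]{Mo}). Let $c,c'$ be cocycles representing classes in $\Sel_2(J)$. Choose a cochain $\tilde c$ with values in $J[4]$ such that $2\tilde c=c$. Choose a $2$-cochain $\varepsilon$ with values in $\overline\Q{}^\times$ such that $\partial\varepsilon=\partial\tilde c\cup c'$. At each place $v$, choose a \emph{Kummer lift} of $c$, that is, a cocycle $b_v:\sigma\mapsto\sigma P-P$ with $P\in J(\overline\Q_v)$ and $2b_v=c$. Then
\begin{equation}\label{eq:ctdef}
\langle c,c'\rangle=\sum_v\inv_v\bigl((\tilde c-b_v)\cup c'-\varepsilon\bigr).
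\end{equation}

We make these choices for all $S,S',D$ at once. Let $\chi_k$ be the $\F_2$-valued character of $\Q(\sqrt{p_kq_k})$, and put $\chi_D=\sum_{k\in D}\chi_k$. Identify $J_D(\overline\Q)$ with $J_\varnothing(\overline\Q)$, the Galois action being twisted by $(-1)^{\chi_D}$. Write $\partial_D$ for the twisted coboundary and $\partial=\partial_\varnothing$. Choose cochains $\tilde c_i$ with $2\tilde c_i=c_i$, and put $\tilde c_S=\sum_{i\in S}\tilde c_i$. From the formula for the coboundary,
\[
\partial_D\tilde c_i=\partial\tilde c_i+\chi_D\cup c_i.
\]
Restriction gives an isomorphism $H^3(\Q,\mu_2)\cong H^3(\R,\mu_2)$ \cite[I.4.10]{Mi}, and the class of $c_j$ is trivial over $\R$. So there are cochains $\varepsilon_{ij},\varepsilon_{ijk}$ with values in $\mu_2$ such that
\[
\partial\varepsilon_{ij}=\partial\tilde c_i\cup c_j,\qquad \partial\varepsilon_{ijk}=\chi_k\cup c_i\cup c_j.
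\]
We take $\varepsilon=\sum_{i\in S,\,j\in S'}(\varepsilon_{ij}+\sum_{k\in D}\varepsilon_{ijk})$, which is trilinear.

At any place $v$, the restrictions of the $\chi_k$ generate a group of order at most $2$. Indeed, they are trivial at $2$ and $\infty$; only $\chi_k$ is nontrivial at $p_k$ or $q_k$ for $k\geq1$; and they are unramified elsewhere. Thus $J_D$ over $\Q_v$ is one of at most two twists, indexed by a linear function $\iota=\iota_v(D)\in\F_2$.

Suppose first that $v\neq q_1,\ldots,q_\nu$. Choose a Kummer lift $b_i^\iota$ of $c_i$ for each twist, and put $\mu_i^\iota=\tilde c_i-b_i^\iota$. This cochain has values in $M$. With $b_v=\sum_{i\in S}b_i^\iota$, we get
\begin{equation}\label{eq:linear}
\tilde c_S-b_v=\sum_{i\in S}\bigl(\mu_i^0+\iota_v(D)(\mu_i^0+\mu_i^1)\bigr).
\end{equation}

Now let $v=q_j$, so that $\iota=1$ exactly when $j\in D$. If $j\notin D$, then $j\notin S$. We define $\mu_i^0$ as before for $i\neq j$, put $\mu_j^0=0$, and again obtain $\tilde c_S-b_v=\sum_{i\in S}\mu_i^0$.

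If $j\in D$, let $\gamma$ be a cocycle representing the nonzero unramified class, and choose $\tilde\gamma$ with $2\tilde\gamma=\gamma$. Let $(\Gamma_{ij})$ be the adjacency matrix, with entries $0,1\in\Z$. For $i\neq j$, we can write $c_i=\Gamma_{ij}\gamma+\partial(2P_i)$ locally, with $P_i\in J_D[4]$. Put $b_i^1=\partial_DP_i$, and let $b_j^1$ be a Kummer lift of $c_j$. The number $n_j$ of neighbors of $j$ in $S$ is even, so $b_v=\sum_{i\in S}b_i^1$ is a Kummer lift of $c_S$. The cochains $\mu_i^1=\tilde c_i-b_i^1-\Gamma_{ij}\tilde\gamma$ have values in $M$, and
\[
\tilde c_S-b_v=\sum_{i\in S}\mu_i^1+n_j\tilde\gamma=\sum_{i\in S}\mu_i^1+\frac{n_j}2\gamma.
\]
So \eqref{eq:linear} holds at $q_j$, apart from the extra term $\frac12n_j\gamma$ when $j\in D$.

By Lemma~\ref{lem:local}(c), the invariant of $\gamma\cup c_{S'}$ at $q_j$ is nonzero exactly when $j\in S'$. The extra terms therefore contribute $\sum_{j\in S'}n_j/2=e(S,S')/2$ to \eqref{eq:ctdef}. At each place, what remains is the invariant of a cocycle that is a value of a trilinear function into the space of $\mu_2$-valued $2$-cochains. Extend $\inv_v$ linearly from cocycles to this whole space. There are finitely many triples $(S,S',D)$, so one finite set of places accounts for all nonzero terms of \eqref{eq:ctdef}. Summing over that set gives $\Phi$.
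\end{proof}

\subsection{A sum in which the trilinear part cancels}

Let $\Gamma_0$ be the bipartite graph with parts $\{1,2,3\}$ and $\{1',2',3',*\}$, in which $i\sim j'$ for $i\neq j$, and $i\sim*$ for all $i$. The neighborhoods of $1',2',3',*$, together with the three singletons, are the points of the Fano plane $\PP^2(\F_2)$. Consider the seven pairs
\begin{equation}\label{eq:seven}
(\{i\},\{i'\}),\qquad(\{1,2,3\}\setminus\{i\},\{i',*\}),\qquad(\{1,2,3\},\{1',2',3'\}),
\end{equation}
where $i=1,2,3$. They have three properties.
\begin{enumerate}
\item[(i)] In each pair $(S_0,S_0')$, both sets are even in $S_0\cup S_0'$. Indeed, the induced graphs are two isolated vertices, a square, and a hexagon.
\item[(ii)] Each element of $\{1,2,3\}\times\{1',2',3',*\}$ lies in exactly two of the sets $S_0\times S_0'$.
\item[(iii)] The sum of the numbers $\frac12e(S_0,S_0')$ is $3\cdot0+3\cdot2+3$, which is odd.
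\end{enumerate}

Let $r\geq1$. Replace each vertex $x$ of $\Gamma_0$ by an ordered set $V_x$ of $r+1$ vertices, and join all of $V_x$ to all of $V_y$ when $x\sim y$. Let $\Gamma_r$ be the disjoint union of $r$ copies of the resulting graph.

\begin{proposition}\label{prop:fano}
For any realization of $\Gamma_r$, there are a set $D$ and sets $S_1,\ldots,S_r,S_1',\ldots,S_r'$, all even in $D$, such that the matrix $\bigl(\langle c_{S_a},c_{S_b'}\rangle_D\bigr)_{a,b}$ is invertible.
\end{proposition}

\begin{proof}
A \emph{state} of one of the $r$ copies consists of a pair $(S_0,S_0')$ from \eqref{eq:seven} and a nonempty subset $D_x\subset V_x$ for each $x\in S_0\cup S_0'$. To a state we attach the sets
\[
D=\bigcup_xD_x,\qquad S=\{\min D_x:x\in S_0\},\qquad S'=\{\min D_x:x\in S_0'\}.
\]
By (i), both $S$ and $S'$ are even in $D$. Each pair in \eqref{eq:seven} underlies an odd number of states, and $e(S,S')=e(S_0,S_0')$. So (iii) gives
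\begin{equation}\label{eq:odd}
\sum_{\rm states}\tfrac12e(S,S')=1\quad\text{in }\F_2.
\end{equation}

Next let $i,j$ be vertices of the copy, and let $P$ be a polynomial over $\F_2$ of degree at most $r$ in the indicator vector of $D$. We claim that
\begin{equation}\label{eq:even}
\sum_{\rm states}\mathbf 1_S(i)\,\mathbf 1_{S'}(j)\,P(D)=0.
\end{equation}
Let $i\in V_x$ and $j\in V_y$. Only the pairs with $(x,y)\in S_0\times S_0'$ contribute. Fix such a pair, and let $w\in S_0\cup S_0'$ be different from $x$ and $y$. A polynomial of degree at most $r$ has sum zero over $\F_2^{r+1}$. So summing over the nonempty subsets $D_w$ has the same effect as setting $D_w=\varnothing$. After doing this for every such $w$, we are left with a sum over $D_x$ and $D_y$ that does not depend on the pair. Now \eqref{eq:even} follows from (ii).

Choose a state for each copy, giving sets $D_a,S_a,S_a'$ for $1\leq a\leq r$, and put $D=\bigcup_aD_a$. There are no edges between different copies, so all the $S_a$ and $S'_a$ are even in $D$. By Proposition~\ref{prop:ct},
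\[
\det\bigl(\langle c_{S_a},c_{S_b'}\rangle_D\bigr)=\sum_{E\subset\{1,\ldots,r\}}\det\bigl(\Phi(S_a,S_b',D)\bigr)_{a,b\in E}\ \prod_{a\notin E}\tfrac12e(S_a,S_a').
\]
We sum this over all $r$-tuples of states. Suppose that $a\in E$, and fix the states of the other copies. The term indexed by $E$ is then linear in the indicator vector of $S_a$, linear in that of $S_a'$, and of degree at most $r$ in that of $D_a$. Its sum vanishes by \eqref{eq:even}. The term with $E=\varnothing$ has sum $1$ by \eqref{eq:odd}. Hence at least one of the determinants is nonzero.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\noindent\textbf{Proof of Theorem~\ref{thm:sha}:}
Apply Proposition~\ref{prop:graph} to $\Gamma_r$. By Lemma~\ref{lem:family} and Proposition~\ref{prop:fano}, there are $\gg X^{n+1}$ forms $f\in\FF(X)$ with an integer $d=d_D$ for which the Cassels--Tate pairing on $\Sel_2(J_d)$ has rank at least $r$. The pairing factors through $\Sha(J_d)[2]$, so this group has dimension at least $r$. The curve $C_d$ is locally soluble by Lemma~\ref{lem:local}.

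The integer $d$ divides the product of the primes in $T$, which is independent of $f$ and $X$. So $H(df)\ll X$. The forms $df$ are distinct, because $f$ is primitive and $d>0$. This holds for all large $X$, and the theorem follows.\hfill$\Box$

\medskip

To pass from binary forms to pairs of matrices, we use Bhargava's count of integral orbits (\cite[\S4]{B1}; see also \cite[Theorem 36]{BGW}). Let $\mathcal U$ be the set of real pairs $(A,B)$ whose invariant form has nonzero discriminant and height less than $1$. Then a fundamental domain for $\GL_n(\Z)$ on $\mathcal U$ has finite volume $\omega$. Moreover, the number of $\GL_n(\Z)$-orbits of integral pairs whose invariant form is irreducible of height less than $X$ is $(\omega+o(1))X^{n+1}$.

\begin{lemma}\label{lem:small}
Let $\epsilon>0$. For large $X$, all but at most $2\epsilon X^{n+1}$ of these orbits contain a pair whose entries are $O_\epsilon(X^{1/n})$.
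\end{lemma}

\begin{proof}
The group $\GL_n(\Z)/\{\pm1\}$ acts properly discontinuously on $\mathcal U$, and freely outside a closed null set. So there is a finite union $\Omega\subset\mathcal U$ of bounded boxes that injects into the quotient and has volume greater than $\omega-\epsilon$. The space of pairs has dimension $n(n+1)$, and the invariant form has degree $n$ in the entries. Hence $X^{1/n}\Omega$ contains $(\operatorname{Vol}(\Omega)+o(1))X^{n+1}$ pairwise inequivalent integral pairs, whose invariant forms have height less than $X$. By Hilbert's irreducibility theorem, all but $o(X^{n+1})$ of these pairs have irreducible invariant form. Comparison with Bhargava's count proves the lemma.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:lin}:}
Apply Propositions~\ref{prop:graph} and~\ref{prop:fano} to $\Gamma_1$. For $\gg X^{n+1}$ forms $f\in\FF(X)$, we obtain sets $S,S'$ even in $D$ with $\langle c_S,c_{S'}\rangle_D\neq0$. Put $d=d_D$ and $z=\prod_{i\in S}z_i$. By (R3) and Proposition~\ref{prop:pencil}(a), both $F_{\alpha_D}$ and $F_{\alpha_Dz}$ define elements of $\Sha(J_d)$, and
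\[
[F_{\alpha_Dz}]=\pm[F_{\alpha_D}]+j_d(c_S).
\]
So for some $\alpha\in\{\alpha_D,\alpha_Dz\}$, the class $[F_\alpha]$ has nonzero Cassels--Tate pairing with $j_d(c_{S'})$. By the homogeneous space definition of the pairing \cite{PS}, the locally soluble variety $F_\alpha$ has a Brauer--Manin obstruction. In particular, $F_\alpha(\Q)=\varnothing$.

Let $Q$ be twice the product of the primes in $T$. The ideal $\alpha\fn$ has even valuations away from $Q$, so $(\alpha)=\fe\fs^2\fn^{3-n}$ for a squarefree ideal $\fe$ dividing $Q$. By \eqref{eq:diff},
\[
\alpha\fs^{-2}/f'(\theta)=\fe\fn\fd^{-1}.
\]
Therefore both $G_\alpha$ and $G_{\alpha\theta}$ are integral on the lattice $\fs^{-1}$, and $G_\alpha$ has determinant $\pm N(\fe)f_0$ there. Their Gram matrices form an integral pair $(A,B)$ with $F(A,B)\cong F_\alpha$ and with invariant form $\pm N(\fe)f$. This form is irreducible of height $O(X)$, and it determines $f$.

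We have thus found $\gg X^{n+1}$ distinct $\GL_n(\Z)$-orbits of height $O(X)$ with the required properties. By Lemma~\ref{lem:small} with $\epsilon$ small, at least half of them contain a pair whose entries are $O(X^{1/n})$. The total number of pairs of that size is $O(X^{n+1})$. This holds for all large $X$, and the theorem follows.\hfill$\Box$

\medskip

\noindent\textbf{Proof of Theorem~\ref{thm:rat}:}
Take $g=2$ in Theorem~\ref{thm:lin}. The resulting smooth threefolds contain a line over every completion of $\Q$, and contain no line over $\Q$. By \cite[Theorem A]{BW}, they are rational over every completion and are not rational over $\Q$.\hfill$\Box$

\end{document}
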